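\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{clry}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{deft}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The Calder\'on problem at infinity]{The Calder\'on problem at infinity and inverse scattering at a fixed energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
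We prove that a smooth asymptotically hyperbolic manifold of dimension $n\ge3$ is determined up to isometry by its scattering kernel at one energy, known on an arbitrarily small open set at infinity. Finitely many negative energies are excepted, and at these the conformal class is determined. More generally, we solve the anisotropic Calder\'on problem for potentials which blow up like the inverse square of the distance to the boundary. The proof uses an angular limiting Carleman weight and the convexity of the distance function in negative curvature. For general smooth metrics, one energy was previously known to determine only the Taylor series at infinity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

The subject of this paper is the anisotropic Calder\'on problem when the boundary lies at infinite distance.

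In the classical problem, $(M,g)$ is a compact Riemannian manifold with boundary, of dimension $n\ge3$. The Dirichlet-to-Neumann map (DN map) sends the boundary value of a harmonic function to its normal derivative. Pulling back $g$ by a diffeomorphism that fixes the boundary does not change this map, and one asks whether there is any other ambiguity. For a long time the answer was known only under structural assumptions: for conformally Euclidean metrics \cite{SU}, for real-analytic metrics \cite{LeU,LaU,LTU}, and within certain conformal classes admitting limiting Carleman weights \cite{DKSU,DKLS}. Results near Euclidean and conformally Euclidean metrics were obtained in \cite{UW,Lin,MS}. The recent preprint \cite{OA} gives a solution for arbitrary smooth metrics on a compact manifold, with measurements on any open part of the boundary.

An asymptotically hyperbolic manifold is a complete manifold whose metric becomes smooth up to a boundary after a conformal change, and whose curvature tends to $-1$ there. Solutions of $(-\Delta-E)u=0$ have two leading coefficients at infinity. The scattering matrix at energy $E$ maps one to the other, and it takes the place of the DN map. In conformal geometry it is a fractional conformal Laplacian of the boundary \cite{GZ,CG}. In holography its kernel is the boundary two-point function of a scalar field of given mass \cite{Wi}. The inverse problem at a fixed energy is to recover the manifold and its metric from this one operator.

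If the scattering matrix is known at \emph{all} energies, one can use the wave equation, and uniqueness was proved by S\'a Barreto \cite{SB}, and by Hora and S\'a Barreto \cite{HS} for partial data. At one energy, Joshi and S\'a Barreto \cite{JS} showed that the Taylor series of the metric at infinity is determined, if the energy avoids a countable set. Global results at one energy concern special classes, such as Einstein metrics \cite{GS} and metrics for which the equation separates \cite{Go}; see also \cite{Is}.

The difficulty is to pass from the Taylor series to an open set. In the compact problem one attaches a known exterior region to the measured part of the boundary, and the argument of \cite{OA} starts from the Green function in that region. Here there is no such region, because the equation is singular along the boundary.

We solve the fixed energy problem for smooth metrics in every dimension $n\ge3$, with data on any open set at infinity, and with no assumption on the topology or on the geodesic flow.

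\subsection{Statement of results}

All manifolds $M$ are smooth, compact and connected, with nonempty boundary and dimension $n\ge3$. We write $M^\circ$ for the interior, $t$ for a boundary defining function, and $\Delta=\dv\nabla$.

\begin{deft}
A metric $g^+$ on $M^\circ$ is \emph{asymptotically hyperbolic} if $g=t^2g^+$ extends to a smooth metric on $M$ with $|dt|_g=1$ on $\p M$.
\end{deft}

A real energy is written as
\[
E=\tfrac{(n-1)^2}{4}-\nu^2,\quad \nu\in[0,\infty)\cup i\R,\qquad\text{and we put}\quad s=\tfrac{n-1}2+\nu,\quad \mu=\tfrac12+\nu .
\]
The resolvent $(-\Delta_{g^+}-E)^{-1}$ continues meromorphically in $s$ to these values \cite{MM,Gu}. Our standing assumption is that $s$ is not a pole. This is automatic for $\nu\in i\R\setminus\{0\}$ by \cite{Ma}, and for $\nu>0$ it means that $E$ is not an $L^2$ eigenvalue. If $G^+$ is the kernel of the resolvent, the \emph{scattering kernel} is the boundary value
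\[
S(x,y)=\big(t(x)t(y)\big)^{-s}G^+(x,y),\qquad x,y\in\p M,\quad x\ne y .
\]
Up to a constant depending on $s$, it is the kernel of the scattering matrix away from the diagonal \cite{JS,GZ}.

Below, $M_1,M_2$ are two $n$-dimensional manifolds with defining functions $t_1,t_2$. A nonempty open subset $\Gamma$ of $\p M_1$ is identified, by a diffeomorphism, with an open subset of $\p M_2$. We say that $S_1=S_2$ \emph{on} $\Gamma$ if the kernels agree at all pairs of distinct points of $\Gamma$.

\begin{MainThm}\label{thm:AH}
Let $g_1^+,g_2^+$ be asymptotically hyperbolic metrics on $M_1^\circ,M_2^\circ$, and suppose that $S_1=S_2$ on $\Gamma$ at one energy $E$. Then there is a diffeomorphism $\Psi:M_1\to M_2$, equal to the identity on $\Gamma$, such that $\Psi^*g_2^+$ is conformal to $g_1^+$. If $E$ is not one of the numbers
\begin{equation}\label{exceptional}
-\tfrac{n-2}{4}\,k(n-1-k),\qquad k=1,\dots,n-2,
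\end{equation}
and in particular if $E\ge0$, then $\Psi^*g_2^+=g_1^+$.
\end{MainThm}

We do not know whether the exceptions \eqref{exceptional} are necessary.

Theorem \ref{thm:AH} follows from a result for Schr\"odinger operators. If $q\in tC^\infty(M)$ is real, then by \eqref{app:lap}
\[
-\Delta_{g^+}+q-E=t^{\frac{n+2}2}\,P\,t^{-\frac{n-2}2},\qquad P=-\Delta_g+V,
\]
where $V$ is real and
\begin{equation}\label{hardy}
t^2V\in C^\infty(M),\qquad t^2V|_{\p M}=\nu^2-\tfrac14 .
\end{equation}
Every real $V$ satisfying \eqref{hardy} arises in this way. We call such an operator $P$ \emph{of type} $\nu$, and we define its scattering kernel as before, under the same standing assumption. There is now a conformal gauge in addition to the diffeomorphisms.

\begin{deft}
A \emph{gauge equivalence} from $P_1=-\Delta_{g_1}+V_1$ to $P_2=-\Delta_{g_2}+V_2$ is a pair $(\Psi,c)$, consisting of a diffeomorphism and a smooth positive function, such that
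\[
\Psi^*g_2=c^{\frac4{n-2}}g_1,\qquad P_1(c\,\Psi^*u)=c^{\frac{n+2}{n-2}}\,\Psi^*(P_2u)\quad\text{for all }u .
\]
\end{deft}

\begin{MainThm}\label{thm:main}
Let $P_1,P_2$ be operators of type $\nu$ on $M_1,M_2$. If $S_1=S_2$ on $\Gamma$, then there is a gauge equivalence $(\Psi,c)$ from $P_1$ to $P_2$, smooth up to the boundary, with $\Psi=\mathrm{Id}$ and $c=1$ on $\Gamma$.
\end{MainThm}

Such equivalences preserve $S$ on $\Gamma$, so nothing more can be recovered. Theorem \ref{thm:main} covers the following situations.
\begin{enumerate}
\item[1.] Scattering by a metric and a short range potential at one energy in the continuous spectrum ($\nu\in i\R$).
\item[2.] The degenerate conductivity equations $\dv_g(t^{1-2\nu}\nabla u)=0$, $0<\nu<1$, which appear in extension problems for fractional operators \cite{CS,CG}. The function $t^{1/2-\nu}u$ solves an equation of type $\nu$.
\item[3.] The compact Calder\'on problem ($\nu=\frac12$ and $V$ smooth), where $S$ is, up to sign, the kernel of the DN map off the diagonal. For $V=0$ this case is due to \cite{OA}. We use no result from that paper, and so obtain another proof.
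\end{enumerate}

Let us describe the method and its origins. We take the following scheme from \cite{OA}. One constructs a mixed Green function $K(x,y)$, which solves the first equation in $x$ and the second in $y$. Its flux through a small sphere around $y$ transfers solutions of one equation to the other. In a suitable gauge the transfer reproduces first order jets. One then shrinks the spheres while improving a bound for the difference of the operators.

To carry this out at infinity we use two further ideas. First, we construct $K$ directly from the scattering kernel, with the limiting Carleman weight $\arg\langle x,\omega_1+i\omega_2\rangle$ from the classification of Dos Santos Ferreira, Kenig, Salo and Uhlmann \cite[Theorem 2]{DKSU}. This reaches pairs of points at an arbitrarily small hyperbolic distance in one step. Second, we take the spheres to be the unit spheres of a negatively curved conformal metric. Its distance function is convex, which both continues $K$ and gives a positive energy identity. The identity, in the spirit of those of Morawetz \cite{Mo} and Pestov \cite{Sh}, replaces the analysis of spherical harmonics in \cite{OA}, and it absorbs the singular potential through a Hardy inequality. The passage from local to global follows the Green function and Poisson embedding methods of \cite{LTU,LLS}, as in \cite{OA}.

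The plan of the paper is the following. Section \ref{sec:green} recalls the structure of Green functions and states a local uniqueness theorem. Sections \ref{sec:carleman}--\ref{sec:tubes} contain the Carleman estimates, the construction of $K$ and the energy estimate. The uniqueness results are proved in Section \ref{sec:unique}. Section \ref{sec:bdry} supplies the boundary determination, and an appendix collects the Riemannian formulas that we use.

\section{Green functions}\label{sec:green}

Points of $\R^n$ are written $x=(x',x_n)$. A function on a half-ball in $\{x_n\ge0\}$ is \emph{flat} if it is smooth and vanishes to infinite order on $\{x_n=0\}$. We use freely the unique continuation principle for second order elliptic equations with smooth coefficients and real principal part.

Let $P$ be of type $\nu$, with Green function $G=(t(x)t(y))^{-\frac{n-2}2}G^+$. Then $G(x,y)=G(y,x)$ and $PG(\cdot,y)=\delta_y$. We recall the theorem of Mazzeo and Melrose \cite{MM}; see also \cite{Gu}, and \cite{JS} for potentials. Blow up the boundary diagonal in $M\times M$, and let $\rho,\rho'$ define the two side faces. Then $G^+$ is the sum of a pseudodifferential kernel of order $-2$, supported near the lifted diagonal and smooth up to the front face, of $(\rho\rho')^s$ times a smooth function on the blown-up space, and of $(t(x)t(y))^s$ times a smooth function on $M\times M$. On the front face it restricts to the resolvent kernel of hyperbolic space.

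It follows that $S=(t(x)t(y))^{-\mu}G$ is smooth on $M\times M$ off the diagonal, and that in coordinates with $t=x_n$
\begin{align}
|\p^\alpha S(x,y)|&\le C_\alpha|x-y|^{2-n-2\re\mu-|\alpha|},\label{G1}\\
|\p^\alpha G(x,y)|&\le C_\alpha|x-y|^{2-n-|\alpha|}\quad\text{if }|x-y|\le y_n/2 .\label{G2}
\end{align}
If $g(0)$ is Euclidean and $y_n=0$, then
\begin{equation}\label{G3}
\lim_{\lambda\to0}\lambda^{2s}S(\lambda x,\lambda y)=C_s|x-y|^{-2s},\qquad C_s\ne0,
\end{equation}
locally uniformly off the diagonal, with all derivatives in $(x,y')$.

\begin{lem}\label{lem:indep}
Each of the following families is linearly independent on every nonempty open subset of $M^\circ$:
\begin{enumerate}
\item $G(\cdot,y)$ and $G(\cdot,z)$, for distinct $y,z\in M^\circ$;
\item $G(\cdot,y)$ and its $n$ first derivatives in $y$, for $y\in M^\circ$;
\item $S(\cdot,y)$ and a tangential derivative of it in $y$, for $y\in\p M$.
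\end{enumerate}
\end{lem}
\begin{proof}
A linear combination, multiplied by $t^\mu$ in case (3), solves $Pu=0$ away from the poles. If it vanishes on an open set, it vanishes everywhere away from the poles. The leading singularities then force the coefficients to vanish.
\end{proof}

The following local result will be used once at infinity, and again with $\mu=0$ at interior points.

\begin{thm}\label{thm:local}
Let $P_k=-\Delta_{g_k}+V_k$, $k=1,2$, be defined on a half-ball centered at $0$, with $V_k$ real and with $g_k$, $x_n^2V_k$ smooth up to the boundary. Suppose that $g_1-g_2$ and $V_1-V_2$ are flat. Let $G_k=(x_ny_n)^\mu S_k$, $\re\mu\ge0$, be symmetric fundamental solutions satisfying \eqref{G1} and \eqref{G2}. Suppose that $S_1-S_2$ vanishes to infinite order on $\{x_n=y_n=0,\ x\ne y\}$.

Then there is a gauge equivalence $(\Psi,c)$ from $P_1$ to $P_2$ in a neighborhood of $0$ in the half-space, with $\Psi-\mathrm{Id}$ and $c-1$ flat.
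\end{thm}

\section{Carleman estimates}\label{sec:carleman}

\subsection{An angular weight}

A vector $(e,b)\in\R^{n-1}\times\R$ with $e\ne0$ defines an oriented \emph{axis} $\{x_n=0,\ e\cdot x'=b\}$. The angle around it is
\[
\theta(x)=\arg(e\cdot x'-b+i|e|x_n)\in[0,\pi].
\]
Dividing the Euclidean metric by the squared distance to the axis identifies the open half-space with the product $((0,\pi)\times\Hy^{n-1},d\theta^2+g_{\Hy})$, where $\Hy^{n-1}$ is hyperbolic space. Let $\beta=\log\cosh\operatorname{dist}(\cdot,p_0)$ for some $p_0\in\Hy^{n-1}$. This function is proper and has bounded gradient and Hessian. We convexify $\theta$ by setting
\begin{equation}\label{weight}
\phi=-\varrho-\delta'\beta,\qquad \varrho=\theta-\delta\theta^2,\qquad 0<\delta'\ll\delta\le\tfrac1{4\pi}.
\end{equation}

\begin{lem}\label{lem:carl}
Let $B\subset\{x_n>0\}$ be open, with compact closure in $[0,\pi)\times\Hy^{n-1}$, and let $C_0>0$. Let $P=-\Delta_g+V$, where $g$ is sufficiently close to the Euclidean metric in $C^4(\overline B)$ and $|V|\le C_0x_n^{-2}$. Then, for $N\ge N_0$ and $\tau\ge\tau_0$,
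\begin{equation}\label{carl}
\|e^{\tau\phi}x_n^{-N}u\|_{L^2}\le C_N\|e^{\tau\phi}x_n^{-N}Pu\|_{L^2},\qquad u\in C_0^\infty(B).
\end{equation}
The constants do not depend on $g$, $V$ or $\tau$.
\end{lem}
\begin{proof}
By \eqref{app:hess}, the Hessian of $-\varrho$ for the metric $e^{-2\delta\theta}(d\theta^2+g_\Hy)$ is
\[
(2\delta-\delta\varrho')\,d\theta^2+\delta\varrho'g_\Hy,\qquad \tfrac12\le\varrho'\le1 .
\]
Thus $-\varrho$ and $\phi$ are strictly convex, and $\langle d\varrho,d\phi\rangle<0$. These properties persist on $\overline B$ for the corresponding conformal multiple of $g$. By \eqref{app:lap} we may work with that metric, at the cost of changing $C_0$. Note that $\varrho$ is comparable to $x_n$ on $B$.

Put $\Phi=\tau\phi-N\log\varrho$. Then $\nabla^2\Phi\ge c\tau g+N\varrho^{-2}d\varrho\otimes d\varrho$ and $-\langle d\varrho,d\Phi\rangle\ge c(\tau+N/\varrho)$. Hence
\[
\nabla^2\Phi(\nabla\Phi,\nabla\Phi)\ge c(\tau^3+N^3\varrho^{-4}),\qquad|\Delta^2\Phi|\le C(\tau+N\varrho^{-4}).
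\]
The cross term between the symmetric and antisymmetric parts of $e^\Phi\Delta e^{-\Phi}$ gives, for real $v\in C_0^\infty(B)$,
\[
\|e^\Phi\Delta e^{-\Phi}v\|^2\ge\int4\nabla^2\Phi(\nabla v,\nabla v)+\big(4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi\big)v^2 .
\]
For large $\tau$ and $N$ the right side is at least $cN^3\|\varrho^{-2}v\|^2$, which absorbs the potential.
\end{proof}

\begin{clry}\label{cor:ucp}
Suppose in addition that $B$ contains $\{\phi>c_1,\ x_n>0\}$, and let $c_2>c_1$. For every $u$ that is smooth in this set,
\begin{multline}\label{holder}
\|x_n^{-N}u\|_{L^2(\phi>c_2)}\le Ce^{C\tau}\|x_n^{-N}Pu\|_{L^2(\phi>c_1)}\\+Ce^{-(c_2-c_1)\tau/2}\|x_n^{-N-2}u\|_{L^2(\phi>c_1)} .
\end{multline}
Consequently, let $g$ be any smooth metric and $|V|\le C_0x_n^{-2}$. A solution of $Pu=0$ near a boundary point, with $x_n^{-N_*}u\in L^2$, vanishes near that point. Here $N_*$ depends only on $C_0$, $n$ and the ellipticity of $g$.
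\end{clry}
\begin{proof}
We may assume the right side finite. Interior estimates on balls of radius comparable to $x_n$ then control $x_n^{-N-1}\nabla u$ away from $\{\phi=c_1\}$. Apply \eqref{carl} to $\chi(\phi)\chi_1(x_n/h)u$, where $\chi$ vanishes near $(-\infty,c_1]$ and equals $1$ beyond $(c_1+c_2)/2$, and $\chi_1$ vanishes near $0$ and equals $1$ near infinity. Letting $h\to0$ gives \eqref{holder}.

For the last claim, a linear map and a dilation make $g$ nearly Euclidean. The sets $\{\phi>c_1\}$ shrink to a boundary point as $c_1\uparrow0$. Let $\tau\to\infty$.
\end{proof}

Unique continuation at infinity of this kind is due to Mazzeo \cite{Ma}.

\subsection{Pairs of equations}

From now on $P_1$ acts in $x$ and $P_2$ in $y$. A \emph{bisolution} is a function $K(x,y)$ with $P_1K=P_2K=0$. Since $P_1+P_2$ is elliptic, bisolutions are smooth and have the unique continuation property. The next two lemmas imitate the $\bar\p$ proof of the Hartogs extension theorem \cite{Eh}.

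\begin{lem}\label{lem:solve}
For $k=1,2$, let $\phi_k$ be a bounded smooth function on an open set $B_k$, equipped with a smooth positive density. Suppose that
\[
\|e^{\tau\phi_k}u\|\le C\|e^{\tau\phi_k}P_ku\|,\qquad u\in C_0^\infty(B_k),\quad\tau\ge\tau_0 .
\]
Put $\phi=\phi_1(x)+\phi_2(y)$. Let $\alpha_1,\alpha_2$ lie in the closure of $C_0^\infty(B_1\times B_2)$ for the norm $\|\alpha\|+\|P_1\alpha\|+\|P_2\alpha\|$. Suppose that $\rho=P_2\alpha_1-P_1\alpha_2$ vanishes on $\{\phi>c\}$.

Then there is a function $v$ with $P_1v=\alpha_1$ and $P_2v=\alpha_2$ on $\{\phi>c\}$, and
\[
\|v\|_{L^2(\phi>c')}\le C_{c'}(\|\alpha_1\|+\|\rho\|),\qquad c'>c .
\]
If $\alpha_1$ vanishes on $\{\phi>c'\}$, then so does $v$.
\end{lem}
\begin{proof}
The closure of $P_1$ from $C_0^\infty(B_1)$ is injective and has closed range. Let $\Pi_\tau$ be the orthogonal projection onto the complement of the range, for the weight $e^{\tau\phi_1}$, and let $E_\tau=P_1^{-1}(1-\Pi_\tau)$. These operators act in $x$, commute with $P_2$, and are uniformly bounded for the norm $\|\cdot\|_\tau=\|e^{\tau\phi}\cdot\|$. With $v_\tau=E_\tau\alpha_1$ we have
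\[
\alpha_1-P_1v_\tau=\Pi_\tau\alpha_1,\qquad P_2\Pi_\tau\alpha_1=\Pi_\tau\rho,\qquad P_2v_\tau-\alpha_2=E_\tau\rho .
\]
The estimate in $y$ therefore gives $\|\alpha_k-P_kv_\tau\|_\tau\le Ce^{c\tau}\|\rho\|$ for $k=1,2$. The estimate in $x$ then gives $\|v_{\tau+1}-v_\tau\|_\tau\le Ce^{c\tau}\|\rho\|$. So $v_{\tau_0+j}$ converges geometrically in $L^2(\phi>c')$ as $j\to\infty$, and its limit is the required $v$. The last claim follows from $\|v_\tau\|_\tau\le C\|\alpha_1\|_\tau$.
\end{proof}

We call $\phi$ a \emph{strict weight} for a metric at a point if, at that point, $d\phi\ne0$ and
\[
\nabla^2\phi(\xi,\xi)+\nabla^2\phi(\nabla\phi,\nabla\phi)>0\quad\text{when }\xi\perp\nabla\phi,\ |\xi|=|\nabla\phi| .
\]
The estimate assumed in Lemma \ref{lem:solve} then holds on a small ball, for every smooth operator with that principal part \cite[Theorem 28.2.3]{Ho}.

\begin{lem}\label{lem:hartogs}
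Let $\phi_1,\phi_2$ be strict weights for $P_1,P_2$ at $x_0,y_0$, vanishing there. Let $f$ be smooth, with $f(x_0,y_0)=0$ and
\[
f(x,y)\ge\phi_1(x)+\phi_2(y)+\delta(|x-x_0|^2+|y-y_0|^2)
\]
near $(x_0,y_0)$, for some $\delta>0$. Then a bisolution defined in $\{f>0\}$ near $(x_0,y_0)$ extends to a neighborhood of this point.
\end{lem}
\begin{proof}
Let $K$ be the bisolution. Take a cutoff $\zeta$ supported in a product of small balls and equal to $1$ near $(x_0,y_0)$. Take $\chi$ with $\chi(f)=0$ for $f\le h/2$ and $\chi(f)=1$ for $f\ge h$. The functions $\alpha_k=\zeta P_k(\chi(f)K)$ are supported in $\{f\le h\}\subset\{\phi\le h\}$. The function $\rho$ is supported in $\{f\le h\}\cap\supp d\zeta$, and for small $h$ this lies in $\{\phi\le c\}$, with $c<0$ independent of $h$.

With $v$ from Lemma \ref{lem:solve}, $\chi(f)K-v$ is a bisolution in a neighborhood of $(x_0,y_0)$ which does not depend on $h$. It equals $K$ on $\{\phi>h\}$, and hence, for small $h$, on $\{f>0\}$ by unique continuation.
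\end{proof}

\section{The mixed Green function}\label{sec:mixed}

In this section we assume the hypotheses of Theorem \ref{thm:local}. After a linear change of coordinates, $g_1(0)$ is Euclidean. We write $O(y_n^\infty)$ for a function all of whose derivatives are $O(y_n^N)$ for every $N$.

\subsection{Continuation from infinity}

\begin{prop}\label{prop:K}
Let $0<\eps<\frac12$. For $y$ in a neighborhood of $0$ depending on $\eps$, there is a bisolution $K$ on $\{\eps y_n<|x-y|<y_n/2\}$ with $K-G_1=O(y_n^\infty)$. The functions obtained for different $\eps$ agree on their common domain.
\end{prop}
\begin{proof}
Use the coordinates obtained by a translation along the boundary and a dilation by a factor $1/\lambda$, in which the given point $y$ becomes $y_0=(0,1)$. Thus $\lambda$ is its original height. On any fixed compact set the metrics tend to the Euclidean one as the original point tends to $0$. The bound $|V_k|\le C_0x_n^{-2}$ is invariant.

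\emph{Step 1: one axis.} Let $x_0\ne y_0$ be an interior point and choose an axis with $(e,b)\cdot(x_0-y_0)>0$. This inequality says that $\omega=\theta(y_0)-\theta(x_0)>0$. Let $\phi_1$ be the weight \eqref{weight}, with $p_0$ the projection of $x_0$. Let $\phi_2$ be the same weight for the reversed axis, whose angle is $\pi-\theta$, with $p_0$ the projection of $y_0$. Then
\[
\phi=\phi_1+\phi_2=\theta(y)-\theta(x)-\pi+\delta\big(\theta(x)^2+(\pi-\theta(y))^2\big)-\delta'(\beta_1+\beta_2).
\]
Take $2\pi^2\delta\le\omega/4$ and $c=\omega/2-\pi$. The set $\{\phi\ge c\}$ is compact in the product of the closed half-spaces. On it $\theta(y)-\theta(x)\ge\omega/4$, so it misses the diagonal. The set $\{\phi>c\}$ contains $\{x_0\}\times\ell$, where $\ell$ is the arc traced by rotating $y_0$ around the axis up to the angle $\pi$. Choose $B_1,B_2$ as in Lemma \ref{lem:carl}, and a cutoff $\zeta$ equal to $1$ near $\{\phi\ge c\}$ which vanishes near the diagonal and near the part of $\p(B_1\times B_2)$ lying in $\{x_ny_n>0\}$.

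Let $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and put
\[
K_0=G_2+\chi(y_n/x_n)(G_1-G_2),\qquad\alpha_k=\zeta P_kK_0 .
\]
Off the diagonal, with all operators acting in $x$,
\[
P_1K_0=(1-\chi)(P_1-P_2)G_2+[P_1,\chi](G_1-G_2).
\]
The first term is supported in $\{x_n\le y_n\}$ and has coefficients flat in $x_n$. The second is supported where $x_n$ and $y_n$ are comparable, and $G_1-G_2$ decays there faster than any power of $x_n$. So $\alpha_1$, and likewise $\alpha_2$, vanishes to infinite order at both faces $x_n=0$ and $y_n=0$. By \eqref{G1} and Taylor's formula, their derivatives are bounded by $C_N\lambda^{-C}(x_ny_n)^N$ for every $N$. Also, $P_2\alpha_1=P_1\alpha_2$ where $\zeta=1$.

Apply Lemma \ref{lem:solve} with the densities $x_n^{-2N}dx$ and $y_n^{-2N}dy$, where $N$ is large. We obtain a bisolution $K=K_0-v$ on $\{\phi>c\}$. Let $W=K-G_1$. For $x$ near $x_0$ and $\phi_2(y)>c_1$, with $c_1$ slightly below $\phi_2(y_0)$, we have
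\begin{equation}\label{Wweight}
\|y_n^{-N}W\|_{L^2}\le C\lambda^{-C},\qquad P_2W=-(P_2-P_1)_yG_1=O(\lambda^\infty y_n^\infty).
\end{equation}
Use \eqref{holder} in $y$, with $N-2$ in place of $N$ and with $\tau$ an arbitrarily large multiple of $\log(1/\lambda)$. It shows that $W=O(\lambda^\infty)$ in $L^2$ near $(x_0,y_0)$. Interior estimates for $P_1+P_2$ give the same bound for all derivatives.

\emph{Step 2: independence of the axis.} The germ of $K$ at $(x_0,y_0)$ has the following property: it continues along $\{x_0\}\times\ell$ as a solution of $P_2K=0$, with $y_n^{-N_*}(K-G_1)\in L^2$ near the end of the arc. By Corollary \ref{cor:ucp}, this property characterizes the germ, and it does not depend on the translation and dilation used. Since $\{\phi>c\}$ is open, the same function $K$ has the property for all nearby pairs of points and all nearby axes.

For $\eps\le|x_0-y_0|\le\frac12$, let $\mathcal A(x_0)$ be the set of unit vectors $(e,b)$ with $|e|\ge\frac1{10}$ that make an angle at most $\pi/4$ with $x_0-y_0$. It is connected because $n\ge3$. These sets form a compact family, so finitely many constructions from Step 1 cover all of them. One $N$ and one neighborhood of $0$ serve for all these constructions. The germ is locally constant on $\mathcal A(x_0)$, and hence constant. The axes assigned to a nearby pair of points are close to $\mathcal A(x_0)$, so nearby germs are represented by the same function. The germs therefore define $K$, independently of $\eps$.
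\end{proof}

\subsection{Transfer of solutions}

The operators are real, so we may replace $K$ and $G_1$ by their real parts for the rest of the proof of Theorem \ref{thm:local}. If $P_1u=0$ in a ball around $y$ of radius larger than $\eps y_n$, define
\begin{equation}\label{T}
T_yu=\int_\Sigma\big(K(\cdot,y)\,\p_{\mathbf n}u-u\,\p_{\mathbf n}K(\cdot,y)\big)\,dS_{g_1} .
\end{equation}
Here $\Sigma$ is a sphere in the domains of $u$ and $K(\cdot,y)$ which encloses $\overline B(y,\eps y_n)$, and $\mathbf n$ is its outer unit normal. By Green's formula the choice of $\Sigma$ is immaterial, and with $G_1$ in place of $K$ the integral equals $u(y)$. As $\Sigma$ can be kept fixed when $y$ varies slightly, the function $Tu(y)=T_yu$ solves $P_2Tu=0$.

Fix a small constant $c_0>0$. For $y$ near $0$, dilating $B(y,c_0y_n)$ to the unit ball turns $P_1$ into an operator close to the Euclidean $-\Delta$. Let $\cH(y)$ be the space of solutions of $P_1u=0$ in $B(y,c_0y_n)$ whose boundary values are those of harmonic polynomials of degree at most two. The map
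\begin{equation}\label{jets}
\cH(y)\ni u\longmapsto\big(u(y),\ y_n\p u(y),\ y_n^2(\p^2u(y))^\circ\big)
\end{equation}
is an isomorphism with uniformly bounded inverse. Here $\cH(y)$ carries the supremum norm, and $^\circ$ denotes the trace-free part with respect to $g_1(y)$. Let $u_y^0,u_y^1,\dots,u_y^n\in\cH(y)$ have vanishing trace-free Hessian at $y$ and the same $1$-jets there as $1,x_1-y_1,\dots,x_n-y_n$. They depend smoothly on $y$, and each derivative costs a factor $C/y_n$.

\begin{lem}\label{lem:gauge}
There is a gauge transformation $(\Psi,c)$ of $P_2$, independent of $\eps$ and with $\Psi-\mathrm{Id}$ and $c-1$ flat, after which $K$ in Proposition \ref{prop:K} can be chosen so that, for small $\eps$,
\begin{equation}\label{normal}
T_yu_y^j=u_y^j(y)\quad(0\le j\le n),\qquad K(x,y)=T_y\big(G_1(x,\cdot)\big).
\end{equation}
\end{lem}
\begin{proof}
For $|z-y|<c_0y_n/4$ we have $T_yu^j_z=u_z^j(y)+O(y_n^\infty)$. Apply the implicit function theorem in the variable $(z-y)/y_n$ to the equations $T_yu_z^j=0$, $1\le j\le n$. It gives a smooth solution $z=\Psi(y)=y+O(y_n^\infty)$. Put $c(y)=T_yu^0_{\Psi(y)}=1+O(y_n^\infty)$. Transform $P_2$ by $(\Psi,c)$, and define the new kernel at $(x,\Psi(y))$ to be $K(x,y)/c(y)$. This gives the first identity. All flatness properties are preserved, because the derivatives of $V_k$ and $G_1$ grow only polynomially in $1/y_n$.

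Now replace $K$ by $T_y(G_1(x,\cdot))$. This is a bisolution equal to $G_1+O(y_n^\infty)$. By Green's representation formula it defines the same functional \eqref{T}.
\end{proof}

\section{Tubes around the diagonal}\label{sec:tubes}

We fix the exponents
\[
b=\frac n2+\frac34,\qquad\gamma=\frac1{4n+64} .
\]
In this section $P_1=-\Delta_g+V$ is defined on the half-ball of radius $10$, with $|V|\le C_0x_n^{-2}$. The metric $g$ extends to the full ball and is close to the Euclidean metric in $C^5$. The operator in the variable $y$ is $L=P_1+H$, where $H$ is a real second order operator. We write $|H|_1(y)$ for the largest absolute value of its coefficients and their first derivatives at $y$.

\subsection{A negatively curved conformal metric}

Let $\psi(y)=y_n+|y'|^2-1$. For $0<\sigma\le1$ put
\[
w_\sigma(a)=A\int_a^\infty e^{A(200-\xi)}\Big(1+\big(\xi+\sqrt{\xi^2+\sigma^2}\big)^{-2}\Big)\,d\xi,\qquad r_\sigma=r_0e^{-w_\sigma(\psi)} .
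\]
Here $A$ is a large fixed constant and $r_0$ will be small. We often omit the index $\sigma$. The function $r_\sigma$ increases with $\sigma$ and with $y_n$. As $\sigma\to0$, it tends to zero on $\{\psi<0\}$ and stays bounded below on $\{\psi\ge\frac12\}$.

In the relevant range of $a$, we have $w_\sigma(a)\ge c/\max(a,\sigma)$, and each derivative of $w_\sigma$ is bounded by a power of $1/\max(a,\sigma)$, up to a constant. Hence the derivatives of $\log r$ are bounded by powers of $1+|\log r|$. In particular, any fixed product of them is $O(r^{-\gamma/2})$, uniformly in $\sigma$ and $r_0\le1$.

Let $\hat g=r^{-2}g$. Since $w_\sigma''\ge A|w_\sigma'|$, $|w_\sigma'|\ge A$ and $d\psi\ne0$, formula \eqref{app:curv} bounds the sectional curvatures of $\hat g$ above by $r^2(C+C|w'_\sigma|-cA|w_\sigma'|)$. We fix $A$ so that
\begin{equation}\label{curv}
\sec_{\hat g}\le-r^2,\qquad|\mathrm{Riem}|_{\hat g}\le Cr^{2-\gamma/2},\qquad|\nabla\mathrm{Riem}|_{\hat g}\le Cr^{3-\gamma/2}.
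\end{equation}

Let $d=d_\sigma(x,y)$ be the distance for $\hat g$. In formulas involving both points, $r$ means $r(y)$. For small $r_0$, the metric $\hat g$ on $B(y,r^\gamma)$ is, after rescaling, as close as we like to the Euclidean metric on the unit ball. Thus on $B(y,r^\gamma/2)$ the function $d^2$ is smooth, $rd/|x-y|$ is close to $1$, and $d$ has positive derivative along Euclidean rays from $y$. By \eqref{curv} and \eqref{app:second}, for tangent vectors $X$ at $x$ and $Y$ at $y$,
\begin{equation}\label{convex}
\tfrac12\nabla^2(d^2)\big((X,Y),(X,Y)\big)\ge c|X-\Pi Y|^2+cr^2d^2\big(|X^\perp|^2+|Y^\perp|^2\big).
\end{equation}
Here $\Pi$ is parallel transport from $y$ to $x$, and $\perp$ denotes the component normal to the geodesic. The same formula gives $\nabla^2d\ge cr^2(|X^\perp|^2+|Y^\perp|^2)$ on $\{d=1\}$.

\subsection{Continuation}

Let
\begin{align*}
\cN&=\{(x,y):|y|<5,\ |x-y|<y_n/2\},\\
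\mathcal Z_\sigma&=\{(x,y)\in\cN:d_\sigma\le1,\ |x-y|\le\eps y_n\}.
\end{align*}
Given $r_0$, we take $\eps$ so small that for $|y|\le5$
\begin{equation}\label{eps}
4\eps y_n<r_\sigma(y)\quad\text{whenever }\sigma=1\text{ or }\psi(y)\ge\tfrac12 .
\end{equation}

\begin{lem}\label{lem:shrink}
Let $r_0$ be small, let $\sigma'<\sigma$, and suppose that $|H|_1\le(2r_{\sigma'})^b$ for $|y|<5$. Then a bisolution for $(P_1,L)$ on $\cN\setminus\mathcal Z_\sigma$ extends to $\cN\setminus\mathcal Z_{\sigma'}$, and to a neighborhood of $\{d_{\sigma'}=1\}$ in $\cN$.
\end{lem}
\begin{proof}
Consider any parameter in $[\sigma',\sigma]$ up to which the extension has been made. By \eqref{eps}, the set $\{d=1,\ |x-y|\le\eps y_n\}$ is compact in $\cN$. At a point $(x_0,y_0)$ of this set, use normal coordinates for $\hat g$ at both points, and let
\[
\phi_1(X)=\langle\nabla_xd,X\rangle+cr^2\big(\tfrac14|X^\perp|^2-\tfrac18\langle\nabla_xd,X\rangle^2\big),
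\]
with $c$ from the bound for $\nabla^2d$. Define $\phi_2(Y)$ in the same way. Then
\[
d-1-\phi_1-\phi_2\ge\tfrac18cr^2(|X|^2+|Y|^2)+O(|X|^3+|Y|^3).
\]
Both functions are strict weights for $\hat g$, with margin $cr^2/4$. The metric defined by the principal part of $r^2L$ differs from $\hat g$ by $O(r^b)$ in $C^1$. Since $b>2$, the weight $\phi_2$ is strict for $L$ too.

Lemma \ref{lem:hartogs} now extends the bisolution near $(x_0,y_0)$. Choose the neighborhoods to be products in the collar of $\{d=1\}$ given by the Euclidean rays from $y$. Unique continuation along these rays shows that the local extensions agree with one another and with the given function. By compactness the parameter can be decreased. The extensions for different parameters agree, since the fibers of $\cN\setminus\mathcal Z_\sigma$ over $y$ are connected. As $d_\sigma$ is continuous in $\sigma$, they also pass to a decreasing limit of parameters. This proves the lemma.
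\end{proof}

\subsection{The energy estimate}

For a small constant $c_1\le c_0$, define the outer radius
\[
R(y)=c_1\,\frac{y_nr^\gamma}{y_n+r^\gamma},
\]
which is comparable to $c_1\min(y_n,r^\gamma)$.

\begin{prop}\label{prop:energy}
Let $c_1,r_0$ be small and let $|H|_1\le(2r)^b$. Let $Z$ be real and smooth on $\{d\ge1\}$, with compact support in $\cN\cap\{d\ge1,\ |x-y|<4R(y)\}$. Then
\begin{equation}\label{energy}
\iint_{d>1}\frac{Z^2}{r^2y_n^2}\,dx\,dy\le C\iint_{d>1}\frac{|x-y|^2}{r^2}\big(|P_1Z|^2+|LZ|^2\big)\,dx\,dy .
\end{equation}
The constant does not depend on $\sigma$ or $r_0$. No boundary condition is imposed on $\{d=1\}$.
\end{prop}
\begin{proof}
In this proof all derivatives, norms and integrals refer to $\hat g\oplus\hat g$ on $\{d>1\}$. Let $u=(r(x)r(y))^{\frac{n-2}2}Z$, and let $\hat P,\hat L$ be the conformal transforms of $P_1,L$ as in \eqref{app:lap}. Then $\hat P=-\Delta_x+\hat V$. The operator $\hat L$ has principal part $-(\hat g^{-1}+k)^{ij}\nabla_i\nabla_j$, where $k$, $\nabla k$ and the first order coefficients are $O(r^b)$. Both zero order coefficients are $O(r^2y_n^{-2}+r^{2-\gamma/2})$.

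Put $\kappa=c_1+r_0^{\gamma/2}$. Since $rd\le CR$ and $b\ge9/4$,
\begin{equation}\label{small}
d\,(r^2y_n^{-2}+r^{2-\gamma/2})\le C\kappa\,r/y_n,\qquad r^b\le\kappa r^2 .
\end{equation}
Define $\cD u=\nabla_xu+\Pi\nabla_yu$ and
\begin{gather*}
N_0=\|ru/y_n\|,\quad N_1=\|\cD u\|,\quad N_2=\|rd\,\nabla_x^\perp u\|,\quad N_3=\|rd\,\nabla u\|,\\
F=\|d\,\hat Pu\|+\|d\,\hat Lu\| .
\end{gather*}
The estimate \eqref{energy} is equivalent to $N_0\le CF$.

\emph{Step 1: a Hardy inequality.} Let $e=r^2y_n^{-1}\p_{y_n}$, and consider the vector field $\mathcal E=(\Pi e,e)$ on the product. It annihilates $d$, and $|\mathcal Eu|\le Cry_n^{-1}|\cD u|$. Since $r$ increases with $y_n$ and $g$ is nearly Euclidean,
\[
\dv_ye=r^n|g|^{-1/2}\p_{y_n}\big(|g|^{1/2}r^{2-n}y_n^{-1}\big)\le-\tfrac34r^2y_n^{-2}.
\]
By \eqref{curv} and \eqref{app:jacobi}, $\dv_x(\Pi e)=O(r^{\gamma/2})r^2/y_n$. Thus $-\dv\mathcal E\ge\frac12r^2y_n^{-2}$. Integrating $\dv(u^2\mathcal E)$, which produces no boundary term, gives
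\begin{equation}\label{step1}
N_0\le CN_1 .
\end{equation}

\emph{Step 2: the radial derivative.} Fix $y$ and let $\p_d$ be the radial derivative in $x$. Let $f=(d-1)d^2$, which vanishes at $d=1$ and satisfies $d^2\le f'\le3d^2$. Since $\nabla^2d=O(1/d)$, integration by parts in $x$ gives
\[
\int(\Delta_xu)f\,\p_du=\int\tfrac12f'\big(|\nabla_x^\perp u|^2-|\p_du|^2\big)+O\big((d-1)d\big)|\nabla_xu|^2 .
\]
Multiplying $\Delta_xu$ by $(d-1)^2u$ instead gives
\[
\int(d-1)^2|\nabla_xu|^2\le C\int u^2+d^4|\Delta_xu|^2 .
\]
Together with the Cauchy--Schwarz inequality, these imply
\[
\int d^2|\nabla_xu|^2\le C\int d^2|\nabla_x^\perp u|^2+u^2+d^4|\Delta_xu|^2 .
\]
Multiply by $r^2$ and integrate in $y$. Using $rd\le1$, $|\nabla_yu|\le|\nabla_xu|+|\cD u|$, \eqref{small} and \eqref{step1}, we obtain
\begin{equation}\label{step2}
N_3\le C(N_1+N_2+F).
\end{equation}

\emph{Step 3: the ultrahyperbolic identity.} Let $a=1+k(\nabla_yd,\nabla_yd)$, and consider the indefinite symmetric tensors
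\[
\cG=a\hat g^{-1}\oplus\big(-\hat g^{-1}-k\big),\qquad\cG_0=\hat g^{-1}\oplus(-\hat g^{-1}).
\]
The factor $a$ is chosen so that $\cG(\nabla d,\nabla d)=0$ exactly. Moreover $\cG-\cG_0$ and $\nabla\cG$ are $O(r^b)$. Define
\[
X=\cG\nabla(d^2/2),\qquad J=(Xu)\,\cG\nabla u-\tfrac12\cG(\nabla u,\nabla u)X .
\]
The field $X$ is tangent to $\{d=1\}$, and there $\langle J,\nabla d\rangle=(Xu)^2$. The outer normal of $\{d>1\}$ is a negative multiple of $\nabla d$, so $\int\dv J\le0$. On the other hand,
\begin{multline*}
\dv J=(Xu)\dv(\cG\nabla u)+\langle\nabla_{\cG\nabla u}X,\nabla u\rangle\\
-\tfrac12(\nabla_X\cG)(\nabla u,\nabla u)-\tfrac12\cG(\nabla u,\nabla u)\dv X .
\end{multline*}
By \eqref{curv} and \eqref{app:jacobi},
\[
\dv X=\tfrac12(\Delta_x-\Delta_y)d^2+O(r^bd)=O(\kappa r^2d^2).
\]
Hence the last three terms in $\dv J$ add up to
\[
\tfrac12\nabla^2(d^2)(\cG_0\nabla u,\cG_0\nabla u)+O(\kappa r^2d^2)|\nabla u|^2 .
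\]
As $\cG_0\nabla u=(\nabla_xu,-\nabla_yu)$, inequality \eqref{convex} bounds the integral of this below by $c(N_1^2+N_2^2)-C\kappa N_3^2$.

For the first term, $\dv(\cG\nabla u)$ differs from $\hat Lu-a\hat Pu$ only by the lower order terms estimated in \eqref{small}. Also $|Xu|\le d\,(|\cD u|+Cr^b|\nabla u|)$. We arrive at
\[
N_1^2+N_2^2\le C(F+\kappa N_0+\kappa N_3)(N_1+\kappa N_3)+C\kappa N_3^2 .
\]
For small $\kappa$, this and \eqref{step1}, \eqref{step2} give $N_0+N_1+N_2\le CF$.
\end{proof}

\section{Uniqueness results}\label{sec:unique}

\subsection{Local uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Put $P_2$ in the gauge of Lemma \ref{lem:gauge}. We show that $P_1=P_2$ near $0$. Let $\lambda=\frac1n\tr(g_1g_2^{-1})$ and $L=\lambda^{-1}P_2=P_1+H$. The coefficients of $H$ are flat, and its principal part is trace-free for $g_1$. Write $W=K-G_1$, so that
\begin{equation}\label{Weq}
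P_1W=0,\qquad LW=-H_yG_1 .
\end{equation}

\emph{Choice of constants.} Fix $c_1$ as in Proposition \ref{prop:energy}, and an integer $N$ with $(N-6)\gamma\ge\frac n2+1$. We then choose, in this order, a small $r_0$, a small $\eps<c_1/10$ satisfying \eqref{eps}, and a small $\eta>0$. Constants denoted by $C$ do not depend on these last three choices or on $\sigma$. Finally we dilate around $0$, normalizing $G_1$ and $K$ so that $G_1$ remains a fundamental solution. This preserves \eqref{G2} and the bound on the potential. By flatness, a sufficiently large dilation puts us in the setting of Section \ref{sec:tubes}, with
\begin{equation}\label{apriori}
|H|_1\le\eta y_n^N,\qquad|\p^\alpha W|\le\eta y_n^N\quad(|\alpha|\le N+1)
\end{equation}
on $\cN\cap\{|x-y|>\eps y_n\}$.

Choose $1=\sigma_1>\sigma_2>\dots\to0$ such that the radii $r_j=r_{\sigma_j}$ satisfy $r_{j+1}\ge r_j/2$. Let $D_j=\{\psi\le1,\ 8y_n\ge r_j^\gamma\}$. We prove by induction that $K$ extends to $\cN\setminus\mathcal Z_{\sigma_j}$, and that
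\begin{equation}\label{induction}
|H|_1\le r_j^b\quad\text{for }|y|<5,\qquad\int_{D_j}\omega_j^2\,dy\le1,
\end{equation}
where
\[
\omega_j(y)=r_j^{-1}\|W(\cdot,y)\|_{L^2(2r_j\le|x-y|\le3r_j)} .
\]
For $j=1$ this follows from \eqref{eps} and \eqref{apriori} if $\eta$ is small.

\emph{A bound for the transfer.} Once $K$ is extended at stage $j$, formula \eqref{T} can be used on spheres of radius $2r_j$ around $y\in D_j$. The second identity in \eqref{normal} persists outside these spheres by unique continuation.

Let $P_1u=0$ and $|u|\le1$ in $B(y,\ell)$, where $8r_j\le\ell\le c_0y_n$. Subtract from $u$ the combination of $u_y^0,\dots,u_y^n$ with the same $1$-jet at $y$, and call the difference $v$. On $B(y,3r_j)$ we have $|v|+r_j|\nabla v|\le Cr_j^2\ell^{-2}$. Let $\chi$ be a standard cutoff between the radii $2r_j$ and $3r_j$. By \eqref{normal} and Green's formula,
\[
T_yu-u(y)=T_yv=\int_{2r_j\le|x-y|\le3r_j}W(\cdot,y)\,P_1(\chi v)\,dV_{g_1} .
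\]
Therefore
\begin{equation}\label{transfer}
|T_yu-u(y)|\le C\ell^{-2}r_j^{\frac n2+1}\omega_j(y).
\end{equation}

\emph{The energy at the next stage.} Assume \eqref{induction} for $j$, and write $r=r_{j+1}$. Then $|H|_1\le(2r)^b$, so Lemma \ref{lem:shrink} extends $K$ to stage $j+1$. Apply Proposition \ref{prop:energy} to
\[
Z=\zeta(\psi(y))\,\chi\big(|x-y|/R(y)\big)\,W .
\]
Here $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[2,\infty)$, while $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$. The support is compact, since $y_n\ge r$ on it. The left side of \eqref{energy} controls $\int_{D_{j+1}}\omega_{j+1}^2$.

By \eqref{G2}, the source in \eqref{Weq} contributes at most
\[
C\iint_{|x-y|\ge r/2}r^{2b-2}|x-y|^{2-2n}\,dx\,dy\le C\int r^{2b-n}\,dy\le Cr_0 .
\]
The commutators with the cutoffs contribute at most $C$ times the integral of
\[
r^{-2}\big(|\nabla W|^2+|x-y|^{-2}W^2\big)
\]
over the set where a cutoff is differentiated. We split this set into three parts.

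Where $\psi\ge\frac12$, the radius $r$ is bounded below independently of $j$, and \eqref{apriori} applies by \eqref{eps}. The contribution is at most $C(r_0)\eta^2$.

Where $\psi<\frac12$ and $y_n\le r^\gamma$, we have $|x-y|\ge2R\ge c_1y_n$. So \eqref{apriori} applies again, and the contribution is at most $C\eta^2$ by the choice of $N$.

In the remaining part, $2R\le|x-y|\le3R$ and $R$ is comparable to $r^\gamma$. Interior estimates for $P_1+L$ on balls of radius $R/10$ bound the gradient term by the term with $W^2$ on a slightly larger set, plus a source term of the size already estimated. On the larger set $y\in D_j$ and $|x-y|\ge R$. By \eqref{normal}, and \eqref{transfer} applied to a multiple of $G_1(x,\cdot)$ with $\ell=R/2$,
\[
|W(x,y)|\le CR^{-n}r^{\frac n2+1}\omega_j(y).
\]
The contribution is thus at most $C\int_{D_j}r^nR^{-n-2}\omega_j^2\,dy+Cr_0\le Cr_0$.

Altogether $\int_{D_{j+1}}\omega_{j+1}^2\le Cr_0+C(r_0)\eta^2\le1$.

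\emph{The coefficients at the next stage.} If $\psi\ge\frac12$ or $y_n\le r^\gamma$, then $|H|_1\le r^b$ by \eqref{apriori}. At any other point $y$, let $\ell=c_0r^\gamma/4$, so that $B(y,\ell)\subset D_{j+1}$. For $u\in\cH(y)$ with $|u|\le1$, put $e=Tu-u$. By \eqref{transfer} at stage $j+1$,
\[
\|e\|_{L^2(B(y,\ell))}\le C\ell^{-2}r^{\frac n2+1}.
\]
Formula \eqref{T} on the sphere of radius $c_0y_n/2$ around $y$, together with \eqref{apriori}, gives $\|e\|_{C^N(B(y,\ell))}\le1$. Taylor's formula now yields
\[
|\p^\alpha e(y)|\le C\big(\ell^{-5-\frac n2}r^{\frac n2+1}+\ell^{N-3}\big),\qquad|\alpha|\le3 .
\]
Since $P_1u=0$ and $LTu=0$, we have $Hu=-Le$. The principal part of $H$ is trace-free, so by \eqref{jets} these equations and their first derivatives determine the coefficients of $H$ and their first derivatives at $y$. They give
\[
|H|_1(y)\le Cy_n^{-3}\sup_u\max_{|\alpha|\le3}|\p^\alpha e(y)|\le Cr^{\frac n2+1-(\frac n2+8)\gamma}=Cr^{b+\frac18}.
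\]
This is at most $r^b$ if $r_0$ is small, and the induction is complete.

Letting $j\to\infty$ shows that $H=0$ on $\{\psi<0\}$. There $P_2=\lambda P_1$, so $g_2=\lambda^{-1}g_1$. Comparing first order terms gives $(n-2)\,d\lambda=0$. Since $\lambda=1$ on the boundary, $P_1=P_2$.
\end{proof}

\subsection{Recovering the operator}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: an open set near infinity.} Fix $p\in\Gamma$. By Proposition \ref{prop:bdry} and Theorem \ref{thm:local}, after conformal gauge changes with factors equal to $1$ on the boundary, we may identify half-balls around $p$ in $M_1$ and $M_2$ so that $P_1=P_2$ on them. The identification is the identity on the boundary.

For $y\in\Gamma$, the function $x_n^\mu(S_1-S_2)(\cdot,y)$ is a solution in the half-ball whose leading coefficient vanishes. By \eqref{recursion} it is flat away from $y$, so it vanishes by Corollary \ref{cor:ucp}. For $x$ in the half-ball, the same argument then applies to $(G_1-G_2)(x,\cdot)$. Thus $G_1=G_2$ in the half-ball.

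Fix a ball $U_0$ whose closure lies in the open half-ball. Call $y\in M_1^\circ$ \emph{matched} if, near $y$, there is a gauge equivalence $(\Psi,c)$ onto an open subset of $M_2^\circ$ with
\begin{equation}\label{matched}
G_1f=c\,\Psi^*(G_2f)\quad\text{for all }f\in C_0^\infty(U_0).
\end{equation}
By Lemma \ref{lem:indep}(1), $y$ determines $\Psi(y)$ and $c(y)$, and $\Psi(y)$ determines $y$. So the local equivalences fit together to an injective one. Let $U$ be the component of the set of matched points that contains $U_0$. Unique continuation in $x$ from $U_0$ gives
\begin{equation}\label{kernels}
G_1(x,y)=c(x)c(y)G_2(\Psi(x),\Psi(y)),\qquad x,y\in U .
\end{equation}

\emph{Step 2: $c$ and $1/c$ are bounded on $U$.} By compactness it suffices to consider a sequence $y_i\in U$ with $y_i\to z_1\in M_1\setminus U$ and $\Psi(y_i)\to z_2\in M_2$. As $\Psi$ is injective, neither limit lies in $\overline{U_0}$. By Lemma \ref{lem:indep}(2) and (3), we can choose $f,f'$ so that, for both $k$, the ratio $X_k=G_kf'/G_kf$ is smooth near $z_k$, up to the boundary, and has nonzero differential at $z_k$. Since $X_1=X_2\circ\Psi$ and $\Psi$ is conformal,
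\[
|dX_1|_{g_1}=c^{\frac2{n-2}}\,|dX_2|_{g_2}\circ\Psi .
\]
So $c(y_i)$ is bounded above and below.

\emph{Step 3: $U=M_1^\circ$.} Otherwise there is a small ball $B\subset U$, with closure in $M_1^\circ$, and a point $z_1\in\p B\setminus U$. Take $y_i\in B$ with $y_i\to z_1$ and $\Psi(y_i)\to z_2$. If $z_2$ were on $\p M_2$, then $G_2f(\Psi(y_i))\to0$. Step 2 and \eqref{matched} would give $G_1f(z_1)=0$ for all $f$, contrary to Lemma \ref{lem:indep}. So $z_2\in M_2^\circ$.

By Lemma \ref{lem:indep}(2), we can choose sources $f_0,\dots,f_n$ such that, for both $k$, the real solutions $w_k^j=\re G_kf_j$ have independent $1$-jets at $z_k$ and $w_k^0(z_k)\ne0$. Then $X_k=(w_k^1,\dots,w_k^n)/w_k^0$ is a chart near $z_k$, and $X_1=X_2\circ\Psi$. Near $z_1$, the subset of $B$ on which $\Psi=X_2^{-1}\circ X_1$ is nonempty, open and closed. Thus $\Psi|_B$ and $c|_B=w_1^0/(w_2^0\circ\Psi)$ extend smoothly across $\p B$ near $z_1$, as a diffeomorphism and a positive function.

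Transform $P_2$ and $G_2$ by this extension, and choose coordinates in which $B=\{x_n<0\}$. The two operators agree on $B$, and by \eqref{kernels} the Green functions agree on $B\times B$. So the hypotheses of Theorem \ref{thm:local} hold on $\{x_n\ge0\}$ with $\mu=0$. The resulting equivalence extends smoothly to $B$ by the identity. We have therefore continued $(\Psi,c)|_B$ to a gauge equivalence near $z_1$. It satisfies \eqref{matched} by unique continuation from $B$. Hence $z_1\in U$, a contradiction.

Exchanging the two manifolds shows that $\Psi$ maps $M_1^\circ$ onto $M_2^\circ$.

\emph{Step 4: the boundary.} By Step 2 and Lemma \ref{lem:conformal}, $\Psi$ extends to a diffeomorphism $M_1\to M_2$, and $c$ to a smooth positive function. Let $y\in\Gamma$. By Step 1 and unique continuation,
\[
t_1^\mu S_1(\cdot,y)=c\,\Psi^*\big(t_2^\mu S_2(\cdot,y)\big)\quad\text{in }M_1^\circ .
\]
Since $S_k(\cdot,y)$ is unbounded exactly at $y$, we get $\Psi(y)=y$. The boundary metrics agree on $\Gamma$ by \eqref{G3}, so $c=1$ there.
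\end{proof}

\subsection{Recovering the metric}

\begin{proof}[Proof of Theorem \ref{thm:AH}]
Theorem \ref{thm:main} gives $\Psi$ with $\Psi^*g_2^+=v^{\frac4{n-2}}g_1^+$, where $v$ is smooth and positive on $M_1$. Both metrics are asymptotically hyperbolic, so $v=1$ on all of $\p M_1$. The pair $(\Psi,v)$ is a gauge equivalence between the operators $-\Delta_{g_k^+}-E$. Applying it to the constant function gives
\[
-\Delta_{g_1^+}v=E\big(v-v^{\frac{n+2}{n-2}}\big).
\]
If $E\ge0$, the maximum principle yields $v=1$.

Let $E<0$. If $v-1$ vanishes to exact order $k\ge1$ on $\p M_1$, the leading terms of the equation give $k(n-1-k)=-4E/(n-2)$. This forces $E$ to be one of the numbers \eqref{exceptional}. For any other $E$, the function $v-1$ is flat. It solves a linear equation with a bounded potential, so it vanishes by \eqref{app:lap} and Corollary \ref{cor:ucp}.
\end{proof}

\section{Boundary determination}\label{sec:bdry}

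The next result is a version of the theorem of Joshi and S\'a Barreto \cite{JS}. We include a proof because we need every energy, and we only know the kernel off the diagonal. The use of the conformal gauge to normalize the determinant follows \cite[Section 8]{DKSU}.

\begin{prop}\label{prop:bdry}
Under the assumptions of Theorem \ref{thm:main}, let $p\in\Gamma$. After conformal gauge changes with factors equal to $1$ on the boundary, the hypotheses of Theorem \ref{thm:local} hold in boundary normal coordinates at $p$.
\end{prop}
\begin{proof}
By \eqref{G3}, the metrics induced on $\Gamma$ agree. Use boundary normal coordinates $z=(z',t)$, in which $g_k=dt^2+h_k(t)$. For $j\ge1$, multiplying $g_k$ by $e^{a(z')t^j}$ changes this normal form by $at^jh_k(0)+O(t^{j+1})$. By induction and Borel's lemma, we may assume that $\det h_k(t)-\det h_k(0)$ is flat. These changes do not affect $S_k$ on the boundary.

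Suppose that for some $j\ge1$
\[
h_1^{-1}-h_2^{-1}=t^jQ+O(t^{j+1}),\qquad V_1-V_2=t^{j-2}q+O(t^{j-1}).
\]
This holds for $j=1$, and the normalization makes $Q$ trace-free. We show that $Q=0$ and $q=0$ at an arbitrary boundary point, which we take to be the origin, with $g_k(0)$ Euclidean.

Let $\mathcal B(u_1,u_2)$ be the difference of the bilinear forms of $P_1$ and $P_2$ on a fixed half-ball. Apply Green's formula to $G_1(\cdot,x)$ and $G_2(\cdot,y)$, divide by $(x_ny_n)^\mu$, and let $x,y$ tend to distinct boundary points near $0$. The face $t=0$ contributes nothing, because $\re\mu>0$. By \eqref{G1} and \eqref{G2}, the integrand near $x$ is bounded by $C|z-x|^{j-n}$, and similarly near $y$. So the limit exists, and
\[
S_2(x,y)-S_1(x,y)=\mathcal B\big(t^\mu S_1(\cdot,x),t^\mu S_2(\cdot,y)\big)+k_0(x,y).
\]
The term $k_0$ comes from the curved part of the boundary and is smooth near $(0,0)$. The left side is zero.

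Let $f_1,f_2$ be derivatives of a large order $N$ of functions in $C_0^\infty(\R^{n-1})$ with disjoint supports. Test the identity against $f_1(x'/\lambda)f_2(y'/\lambda)$, divide by $\lambda^{j+2(n-1)-2s}$, and let $\lambda\to0$. The term $k_0$ disappears because of the vanishing moments. Together with \eqref{G1}, the moments also give an integrable majorant at large rescaled distances. By \eqref{G3} we obtain $J(j)=0$, where
\begin{gather*}
J(\kappa)=\int_{t>0}t^\kappa\big(Q(\p'U_1,\p'U_2)+qt^{-2}U_1U_2\big)\,dz,\\
U_k(z)=t^\mu\int_{\R^{n-1}}|z-(y',0)|^{-2s}f_k(y')\,dy' ,
\end{gather*}
and $Q,q$ are frozen at the origin. The function $J$ is holomorphic for $0<\re\kappa<N$.

The Fourier transform of $U_k$ in $z'$ is a nonzero constant multiple of $t^{1/2}|\xi|^\nu K_\nu(t|\xi|)\hat f_k(\xi)$, with $K_\nu$ the modified Bessel function. For $\re\kappa>2\re\nu$ we have \cite[6.576.4]{GR}
\[
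I(\kappa):=\int_0^\infty\tau^{\kappa-1}K_\nu(\tau)^2\,d\tau=2^{\kappa-3}\,\frac{\Gamma(\frac\kappa2+\nu)\Gamma(\frac\kappa2)^2\Gamma(\frac\kappa2-\nu)}{\Gamma(\kappa)} .
\]
Up to a nonzero constant, $J(\kappa)$ is therefore the pairing of $f_1,f_2$ through the Fourier multiplier
\[
I(\kappa+2)\,Q(\xi,\xi)|\xi|^{2\nu-\kappa-2}+I(\kappa)\,q|\xi|^{2\nu-\kappa}.
\]
Since $Q(\xi,\xi)$ is a harmonic polynomial, the corresponding kernel on $\R^{n-1}\setminus\{0\}$ is
\[
A_2(\kappa)\Gamma\big(s+1-\tfrac\kappa2\big)Q(y,y)|y|^{\kappa-2s-2}+A_0(\kappa)\Gamma\big(s-\tfrac\kappa2\big)q|y|^{\kappa-2s}.
\]
The factors $\Gamma(\frac\kappa2+1-\nu)$ and $\Gamma(\frac\kappa2-\nu)$ cancel in the Fourier transform, so $A_2,A_0$ are holomorphic and nonzero for $\re\kappa>0$.

By analytic continuation, $J(j)=0$ for all $f_1,f_2$ says that the finite part of this kernel at $\kappa=j$ has vanishing derivatives of order $2N$. Thus it is a polynomial. Its two terms belong to different spherical harmonic degrees, so each is a polynomial. But $|y|^{j-2s}$ is a polynomial only when $\Gamma(s-\frac\kappa2)$ has a pole at $j$, and then the finite part contains a logarithm. Hence $q=0$. The same argument gives $Q=0$. By induction, $g_1-g_2$ and $V_1-V_2$ are flat.

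Finally, if $t^\mu\sum_it^ia_i(z')$ is a formal solution of $P_ku=0$, then
\begin{equation}\label{recursion}
i(i+2\nu)a_i=\sum_{l<i}\mathcal P_{il}\,a_l ,
\end{equation}
where the tangential differential operators $\mathcal P_{il}$ depend only on the Taylor series of $g_k$ and $t^2V_k$. Since $\re\nu\ge0$, the coefficient $a_0$ determines all the others. Applying this in each variable shows that $S_1-S_2$ vanishes to infinite order on $\{x_n=y_n=0,\ x\ne y\}$.
\end{proof}

\appendix
\section{Riemannian geometry}

The formulas below are standard; see \cite{Be,Jo}.

\subsection{Conformal changes}

Let $\tilde g=e^{2w}g$. Then
\begin{align}
e^{-\frac{n+2}2w}\Delta_g\big(e^{\frac{n-2}2w}u\big)&=\Delta_{\tilde g}u+e^{-2w}\Big(\tfrac{n-2}2\Delta_gw+\tfrac{(n-2)^2}4|dw|^2\Big)u,\label{app:lap}\\
\tilde\nabla^2f&=\nabla^2f-dw\otimes df-df\otimes dw+\langle dw,df\rangle g,\label{app:hess}\\
e^{2w}\sec_{\tilde g}(\pi)&=\sec_g(\pi)-\tr_\pi\nabla^2w-|dw|^2+\big|dw|_\pi\big|^2,\label{app:curv}
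\end{align}
for every tangent plane $\pi$. The Schouten tensors satisfy
\begin{equation}\label{app:schouten}
\mathrm{Sch}_{\tilde g}=\mathrm{Sch}_g-\nabla^2w+dw\otimes dw-\tfrac12|dw|^2g .
\end{equation}

\begin{lem}\label{lem:conformal}
Let $\Psi:M_1^\circ\to M_2^\circ$ be a diffeomorphism with $\Psi^*g_2=e^{2w}g_1$, where the metrics are smooth up to the boundary and $w$ is bounded. Then $\Psi$ extends to a diffeomorphism $M_1\to M_2$.
\end{lem}
\begin{proof}
The tensor $\Psi^*\mathrm{Sch}_{g_2}$ is bounded, so \eqref{app:schouten} gives $d(e^{-w}|dw|^2)=O(|dw|)$. Thus $(1+e^{-w}|dw|^2)^{1/2}$ has bounded gradient, and $dw$ is bounded. The transformation law of the connection and \eqref{app:schouten} express the derivatives of $(\Psi,d\Psi,w,dw)$ as smooth functions of these quantities and the base point. Hence all derivatives of $\Psi$ are bounded. The same holds for $\Psi^{-1}$.
\end{proof}

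\subsection{The distance function}

Let $x,y$ lie in a convex neighborhood, and let $c:[0,1]\to M$ be the geodesic between them, of length $d$. If $J$ is the Jacobi field with end values $X,Y$, the second variation formula reads
\begin{equation}\label{app:second}
\tfrac12\nabla^2(d^2)\big((X,Y),(X,Y)\big)=\int_0^1|J'|^2-\langle R(J,\dot c)\dot c,J\rangle .
\end{equation}
The same formula with $J^\perp$ in place of $J$ gives $d\,\nabla^2d$.

Suppose that $|\mathrm{Riem}|\le k_0$ and $|\nabla\mathrm{Riem}|\le k_1$ along $c$, with $k_0d^2$ small. Solving the Jacobi equation by iteration shows that $\nabla^2(d^2)=O(1)$. It also shows that both $\frac12\Delta_xd^2$ and $\frac12\Delta_yd^2$ equal $n-\frac13\mathrm{Ric}(\dot c,\dot c)$, evaluated at the midpoint, up to $O(k_1d^3+k_0^2d^4)$. Hence, with $\Pi$ the parallel transport from $y$ to $x$ and $Y$ a fixed vector at $y$,
\begin{equation}\label{app:jacobi}
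(\Delta_x-\Delta_y)d^2=O(k_1d^3+k_0^2d^4),\qquad\nabla_x(\Pi Y)=O(k_0d|Y|).
\end{equation}

\end{document}
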